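\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=false]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\MZ}{\mathsf M\mathbf Z}
\newcommand{\KGL}{\mathsf{KGL}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\RR}{\mathsf R}
\newcommand{\EE}{\mathsf E}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\DD}{\mathbf D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\Hom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pur}{pur}
\DeclareMathOperator{\colim}{colim}
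\DeclareMathOperator{\cofib}{cofib}

\title{\bf Finiteness and duality for integral motives\\ in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a separated scheme of finite type over $\Z$. We show that constructible motives over $X$ with integral coefficients are stable under the six operations and satisfy Verdier duality. No residue characteristic is inverted. Resolution of singularities is used only over $\Q$ and $\F_p$. In mixed characteristic we replace it by local factorizations through regular schemes, which we obtain by tilting elementary extensions of valuation rings.
\end{abstract}
{\small\tableofcontents}

\section{Introduction}

Hoyois, Kelly and {\O}stv{\ae}r \cite{HKO} extended two theorems from characteristic zero to characteristic $p$, with $p$ inverted in the coefficients. One computes the motivic Steenrod algebra. The other describes motives as modules over the motivic cohomology spectrum $\MZ$, and rests on duality. Over fields, $p$ need no longer be inverted. Bachmann and Hopkins \cite{BH} have computed the Steenrod algebra at the characteristic, and integral duality follows by Ayoub's method \cite{Ayo} from the recent resolution theorem over perfect fields \cite{BK}. Here we prove the finiteness and duality theorems over $\Z$.

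An \emph{arithmetic scheme} is a separated scheme of finite type over $\Z$. For a motivic $E_\infty$-ring $\RR$ over $\Z$, let $\M(X)$ be the category of $\RR$-modules in $\SH(X)$. If $a\colon X\to\Spec\Z$ is the structure map, put $\omega_X=a^!\one$ and $\DD=\Hom(-,\omega_X)$.

\begin{theorem}\label{main}
Let $\RR$ be $\MZ$, $\KGL$ or $\MGL$.
\begin{enumerate}
\item On arithmetic schemes, the operations $f^*$, $f_*$, $f_!$, $f^!$, $\otimes$ and $\Hom$ preserve constructible objects.
\item For every constructible $F\in\M(X)$, the map $F\to\DD\DD F$ is an equivalence. On constructible objects, $\DD$ exchanges $f_*$ with $f_!$ and $f^*$ with $f^!$.
\item If $X$ is regular, then $\omega_X$ is invertible.
\end{enumerate}
\end{theorem}

Such theorems were proved by Ayoub in characteristic zero \cite{Ayo}, by Cisinski and D\'eglise with rational coefficients \cite{CD}, and over fields with the characteristic inverted in \cite{CD15,BD}. Assertion (3) is absolute purity, which is known for $\KGL$ \cite{CD}. For purity away from the characteristic, see \cite{Jin}.

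The usual proof generates $\M(X)$ by regular schemes proper over $X$ and applies purity to them. Over $\Z$ it meets two obstacles:
\begin{enumerate}
\item[(a)] Resolution over fields does not produce regular models over $\Z$, and alterations lose the $p$-torsion near the fiber over $p$.
\item[(b)] The purity theorem for $\MZ$ in \cite{Spi} concerns smooth schemes over Dedekind rings, whereas a regular arithmetic scheme can be arbitrarily ramified.
\end{enumerate}

For (a), we show that after a blowup $X'\to X$ in finitely many fibers, the map $X'\to X$ factors \emph{locally} through regular schemes. These are neither proper nor generically finite over $X$, but a nilpotence argument shows that they suffice. To find them, we write an elementary extension of a ramified valuation ring as $D/g$, where the $g$-adic completion of $D/p$ is a valuation ring of characteristic $p$. The same rings $D$ settle (b). We prove purity for the divisor $g=0$ in $\Spec D$, and pass to regular schemes by sheafifying a functorial dilatation.

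Theorem~\ref{main} depends on the resolution theorem \cite{BK}, which we use as a black box in the weak form of Theorem~\ref{res}. We do not prove resolution in mixed characteristic, and we do not treat the sphere spectrum.

Several ideas are borrowed. The ring $D$ imitates Fontaine's $A_{\inf}$ and perfectoid tilting \cite{Sch}. The approximation lemmas come from N\'eron--Popescu desingularization; compare Tang's slicing criterion \cite{Tang}. The use of $K$-theory to prove purity is due to Thomason and Gabber \cite{Tho,Fuj}. For the use of valuation rings in place of resolution, see \cite{KST,BEM}.

In \S\ref{bg} we state the results that we quote. In \S\ref{mr} we deduce Theorem~\ref{main} for $\MZ$ and $\KGL$ from two technical theorems, which are proved in \S\ref{pf}. Cobordism and nearby cycles are treated in \S\ref{app}.

\section{Background}\label{bg}

\subsection{Main categories and functors}

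We assume that $\RR$ is oriented. The category $\M(X)$ is compactly generated. Its compact objects are called \emph{constructible}. They form the thick subcategory generated by the objects $\pi_*\one(n)$ with $\pi$ proper, and they are preserved by $f^*$, $f_!$ and $\otimes$ \cite[\S4.2]{CD}. We always have $\DD f_!\simeq f_*\DD$ and $\DD f^*\simeq f^!\DD$. We call $\RR$ \emph{pure} if $\omega_X$ is invertible for every regular arithmetic scheme $X$.

By $\MZ$ we mean Spitzweck's spectrum \cite{Spi}. Its pullback to any qcqs scheme is the zeroth slice of $\KGL$ \cite[\S1]{BEM}.

For $\EE\in\SH(\Z)$ and a ring $B$, write $\EE(B)$ for the spectrum of sections of the pullback of $\EE$. Write $\Gamma_Y(B,\EE)$ for sections supported on a finitely presented closed subscheme $Y$. We use the same letter for the preimages of $Y$. These functors commute with filtered colimits of rings and satisfy cdh descent and Milnor excision \cite{EHIK1,EHIK2}. On schemes of finite type over a Noetherian base of finite dimension, equivalences of cdh sheaves of spectra are detected on henselian valuation rings \cite{EHIK1}.

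\subsection{Purity maps}

Let $\iota$ be the zero section of $\mathbf A^1_\Z$. Homotopy purity gives a map $\iota_*\one\to\one(1)[2]$. Pulling it back along $g\in B$, we obtain for $Y\subset V(g)$ a map
\[\pur_g\colon\Gamma_Y(B/g,\EE)\to\Gamma_Y(B,\EE(1)[2]),\]
natural in $B$ and $\EE$. If $g$ is a nonzerodivisor, this is the purity map of \cite{DJK}, and such maps are compatible with composition of regular immersions. It is then an equivalence, for all Tate twists, in the following cases:
\begin{enumerate}
\item[(P1)] $B$ and $B/g$ are smooth over $\Z$.
\item[(P2)] $B$ and $B/g$ are regular, and $\EE$ is $\KGL$ or the summand $\MZ_\Q$ of $\KGL_\Q$ \cite[Theorem 13.6.3]{CD}.
\item[(P3)] $B$ is smooth over $\Z$, $g=p$ is a prime, and $\EE=\MZ$ \cite[\S7]{Spi}.
\end{enumerate}
The hypotheses are needed only near $Y$. The analogue of (P2) for \'etale cohomology with invertible torsion coefficients is Gabber's theorem \cite{Fuj}.

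\subsection{Valuation rings and approximation}

Fix a prime $p$ and put $\Lambda=\Z_{(p)}$. A valuation ring is \emph{mixed} if it has characteristic $0$ and residue characteristic $p$. Differentials and cotangent complexes are over $\Lambda$ unless indicated.

\begin{theorem}[{\cite[Overview, Theorem I]{BK}}]\label{res}
Every reduced separated $\F_p$-scheme of finite type receives a projective birational morphism from a smooth $\F_p$-scheme.
\end{theorem}

Its proof, by an anonymous contributor, was posted as Lean code by Bhatt and Koll\'ar. We take the statement from \cite[\S3]{Park}. By the valuative criterion, it implies that every valuation ring over $\F_p$ is \emph{ind-smooth}, that is, a filtered colimit of smooth algebras. Hironaka's theorem gives the same over $\Q$.

\begin{proposition}[{\cite[Theorems 6.5.8 and 6.5.20]{GR}}]\label{gr}
Let $V\subset V'$ be an extension of valuation rings of characteristic $0$. Then $L_{V'/V}$ is concentrated in degree $0$. If the fraction field of $V$ is algebraically closed, $\Omega_{V'/V}$ is torsion-free.
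\end{proposition}

\begin{proposition}\label{np}
\begin{enumerate}
\item If $B$ is a flat $\Lambda$-algebra and $B/p$ is ind-smooth over $\F_p$, then $B/p^N$ is ind-smooth over $\Lambda/p^N$.
\item Let $C$ be a $\Lambda$-algebra of finite type with $C[1/p]$ smooth over $\Q$. After replacing $C$ by a $C$-algebra of finite type that retracts onto it, there is $N\geq2$ with the following property. Let $B\to W$ be a map of flat $\Lambda$-algebras with $B$ Noetherian, and let $\phi\colon C\to W$ and $\sigma\colon C\to B/p^N$ agree in $W/p^N$. Then $\phi$ factors through a smooth $B$-algebra.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) is \cite[07CM]{Stacks}. For (2), by \cite[07CE, 07EZ]{Stacks} we may assume that some $p^c$, $c\geq1$, is strictly standard in $C$. Take $N=4c$ and apply \cite[07CR]{Stacks} to $B\to B\otimes C\to W$.
\end{proof}

\subsection{Motivic cohomology of valuation rings}

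Let $\mathsf F^j$ be the slice filtration of $\KGL$ over $\Z$. It is exhaustive, with graded pieces $\MZ(j)[2j]$. It commutes with pullback because these pieces do.

\begin{proposition}\label{coh}
Assume that every henselian valuation ring of mixed characteristic is a filtered colimit of regular rings. Let $V$ be a henselian valuation ring, $\ell$ a prime, and $j\geq0$.
\begin{enumerate}
\item If $\ell\in V^\times$, then $\MZ/\ell(j)(V)\simeq\tau^{\leq j}R\Gamma_{\text{\rm\'et}}(V,\mu_\ell^{\otimes j})$.
\item If $V$ has characteristic $0$, the map $H^m(V,\Z/\ell(j))\to H^m_{\text{\rm\'et}}(V[1/\ell],\mu_\ell^{\otimes j})$ is bijective for $m<j$ and injective for $m=j$.
\item If $V$ has characteristic $\ell$, then $\MZ/\ell(j)(V)$ lies in cohomological degree $j$.
\item The spectrum $(\mathsf F^j/\ell)(V)$ is $j$-connective.
\end{enumerate}
\end{proposition}

\begin{proof}
By continuity we may assume that $V$ has finite rank. Filtered colimits of regular rings are $F$-smooth \cite{BM}, so the key hypothesis of \cite[\S1.3]{BEM} holds. Hence $\MZ/\ell(j)(V)$ is the truncation $\tau^{\leq j}$ of mod $\ell$ syntomic cohomology; see \cite[\S1.3]{BEM} and \cite[\S5]{Bou}. This gives (1), and (2) follows from \cite[Theorem 1.8]{BM}. Assertion (3) is \cite[Theorem 1.1(5)]{BEM}. For (4), the filtration is complete by \cite[Theorem 1.1(1)]{BEM}, and its $i$th graded piece mod $\ell$ is $i$-connective.
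\end{proof}

\section{Main results}\label{mr}

\subsection{Regular factorizations and purity}

The next two theorems are proved in \S\ref{pf}.

\begin{theorem}\label{fact}
Let $W$ be a henselian local flat $\Lambda$-algebra. Suppose that there is a map to a mixed valuation ring $V$ inducing isomorphisms $W/p^n\cong V/p^n$ for all $n$. Let $C$ be a $\Lambda$-algebra of finite type with $C[1/p]$ smooth over $\Q$. Then every map $C\to W$ factors through a regular $\Lambda$-algebra of finite type.
\end{theorem}

\begin{theorem}\label{pure}
The spectrum $\MZ$ is pure.
\end{theorem}

\subsection{Descent from regular schemes}

In this subsection, $X$ is a flat arithmetic scheme with $X[1/N]$ smooth over $\Z$, for some $N\geq1$. A blowup of $X$ is \emph{admissible} if its ideal contains a power of $N$.

\begin{lemma}\label{cover}
There are an admissible blowup $X'\to X$ and a Nisnevich cover $U\to X'$ such that $U\to X$ factors through a regular arithmetic scheme.
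\end{lemma}

\begin{proof}
Let $\mathfrak X$ be the limit of the admissible blowups, as a locally ringed space. Let $\xi\in\mathfrak X$ have residue characteristic $p\mid N$. The ring $\mathcal O_\xi$ is $p$-torsion-free, and its finitely generated ideals containing a power of $p$ are principal. Thus $\mathcal O_\xi/\bigcap p^n\mathcal O_\xi$ is a mixed valuation ring, and Theorem~\ref{fact} applies to $\mathcal O_\xi^h$. After spreading out over $\Z$, we find that $\Spec\mathcal O_\xi^h\to X$ factors through a regular arithmetic scheme. This is obvious at the other points of $\mathfrak X$.

Each factorization spreads to an \'etale scheme $U_\xi$ over some admissible blowup, with a section over a locally closed subscheme containing the image of $\xi$. The constructible topology of $\mathfrak X$ is compact, so the preimages of finitely many of these subschemes cover $\mathfrak X$. Pull the corresponding $U_\xi$ back to a common blowup $X'$. They form a Nisnevich cover, because $\mathfrak X\to X'$ is surjective.
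\end{proof}

A \emph{system} consists of objects $H_T\in\M(T)$, for all arithmetic schemes $T$ over $X$, and of maps $f^*H_T\to H_{T'}$ for $f\colon T'\to T$. We require these maps to be compatible with composition up to homotopy, and to be equivalences for \'etale $f$.

\begin{lemma}\label{nilp}
Suppose that $H_T=0$ for all regular $T$. Then there is an admissible blowup $X'\to X$ such that $\Gamma(X,H_X)\to\Gamma(X',H_{X'})$ is zero on homotopy groups.
\end{lemma}

\begin{proof}
Let $d=\dim X$. Iterating Lemma~\ref{cover}, we obtain admissible blowups
\[X_{d+1}\to\dots\to X_1\to X_0=X.\]
Each map $H_{X_n}|_{X_{n+1}}\to H_{X_{n+1}}$ is Nisnevich-locally zero, since locally it factors through the pullback of some $H_T$ with $T$ regular. It is therefore zero on homotopy sheaves, and it raises the filtration of the Nisnevich descent spectral sequence by one. The schemes $X_n$ have Nisnevich cohomological dimension at most $d$, so the composite of $d+1$ such maps vanishes on homotopy groups of global sections.
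\end{proof}

\subsection{Proof of the main theorem}\label{proofmain}

We prove (1) and (2) of Theorem~\ref{main} for every pure oriented $\RR$. This covers $\MZ$ by Theorem~\ref{pure}, and $\KGL$ by \cite[Theorem 13.6.3]{CD}.

Call $F$ \emph{good} if $F$ and $\DD F$ are constructible and $F\simeq\DD\DD F$ by the biduality map. Good objects form a thick subcategory stable under twists and proper direct images. Suppose that $\one_X$ is good for every $X$. Then all constructible objects are good, and the theorem follows from the formulas
\[f_*\simeq\DD f_!\DD,\qquad f^!\simeq\DD f^*\DD,\qquad\Hom(F,G)\simeq\DD(F\otimes\DD G).\]

By purity, $\one_X$ and $\omega_X$ are good if $X$ is regular. By cdh descent and induction on the dimension, we may assume that $X$ is integral and replace it by any proper birational model. Theorem~\ref{res} then settles the case of $\F_p$-schemes. Hence every constructible object supported on finitely many closed fibers is good.

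By Hironaka's theorem, it remains to treat integral flat $X$ with $X[1/N]$ smooth over $\Z$. For any arithmetic scheme $T$, let $j\colon T[1/N]\to T$ be the open immersion, let $i$ be its complement, and put $\Psi_T=j_*\one$. We claim that
\begin{equation}\label{claim}
\Psi_X\text{ is constructible}\qquad\text{and}\qquad i^*\DD\Psi_X=0.
\end{equation}
This suffices. Indeed, $\DD j_!\one$ is a shifted twist of $\Psi_X$, so \eqref{claim} shows that $j_!\one$ is good. Since $i_*\one$ is good, so is $\one_X$.

First note that \eqref{claim} holds for every regular $T$ in place of $X$. The fiber $j_!j^*\omega_T$ of $\omega_T\to i_*i^*\omega_T$ is good, and its dual is $\Psi_T$.

There are base change maps $\beta_f\colon f^*\Psi_T\to\Psi_{T'}$, which are invertible for \'etale $f$. For an admissible blowup $\pi\colon X'\to X$, the adjoint $\Psi_X\to\pi_*\Psi_{X'}$ of $\beta_\pi$ is an equivalence. For $t\colon T\to X$, put
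\[H_T=\cofib\bigl(\colim_{G\to\Psi_T}\Hom(t^*\Psi_X,G)\to\Hom(t^*\Psi_X,\Psi_T)\bigr),\]
where $G$ runs over the constructible objects mapping to $\Psi_T$. This is a system, and it vanishes on regular schemes. Apply Lemma~\ref{nilp} to the class of the identity of $\Psi_X$. For some admissible blowup $\pi$, the map $\beta_\pi$ then factors through a constructible object $G$. Thus $\Psi_X$ is a retract of $\pi_*G$, and is constructible.

Next let $K=i_*i^*\DD\Psi_X$ and $H_T=\Hom(\DD\Psi_T,t^!K)$. This is a system, through the canonical maps
\[f^*\Hom(F,G)\to\Hom(f^!F,f^!G)\qquad\text{and}\qquad\DD\beta_f\colon\DD\Psi_{T'}\to f^!\DD\Psi_T.\]
It vanishes for regular $T$, since $\DD\Psi_T$ is then extended by zero from $T[1/N]$, where $t^!K$ vanishes. Apply Lemma~\ref{nilp} to the unit $\DD\Psi_X\to K$. By adjunction, the composite
\[\pi_*\DD\Psi_{X'}\simeq\DD\pi_*\Psi_{X'}\simeq\DD\Psi_X\to K\]
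is zero for some $\pi$. Applying $i^*$, we see that the identity of $i^*\DD\Psi_X$ is zero. This proves \eqref{claim}.\qed

\section{Valuation rings in mixed characteristic}\label{pf}

A \emph{chart} is a smooth $\Lambda$-algebra $A$ with an ideal $\fa$ and a nonzerodivisor $g\in p+\fa^2$. We put $Y=V(p,\fa)\subset V(g)$. For an $A$-algebra $P$ and an ideal $I\ni g$, let $P[I/g]$ be the $P$-subalgebra of $P[1/g]$ generated by $I/g$. This construction commutes with filtered colimits of pairs $(P,I)$, and $P[I/g]/g$ is an algebra over $P/I$.

\subsection{Lifts and tilts}

\begin{lemma}\label{uni}
Let $V\subset V'$ be an extension of mixed valuation rings. The torsion submodules of $\Omega_V\otimes_VV'$ are totally ordered by inclusion.
\end{lemma}

\begin{proof}
By faithful flatness we may assume that $V'$ has algebraically closed fraction field. Let $\bar\Lambda=V'\cap\bar\Q$. By Proposition~\ref{gr}, $\Omega_V\otimes V'$ embeds in $\Omega_{V'}$, and the torsion of $\Omega_{V'}$ is a quotient of $\Omega_{\bar\Lambda}\otimes V'$. Now $\bar\Lambda$ is a union of discrete valuation rings of number fields, whose modules of differentials are cyclic. In a filtered colimit of cyclic $V'$-modules, any two elements generate comparable submodules.
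\end{proof}

\begin{proposition}\label{lift}
Let $(A,\fa,g)$ be a chart, $V$ a mixed valuation ring, and $A/g\to V$ a map sending $\fa$ into $\m_V$. There is a local $A$-algebra $D$, in which $g$ is a nonzerodivisor, such that the $A$-algebra $D/g$ is an elementary extension of $V$.
\end{proposition}

\begin{proof}
We construct $g$-torsion-free $A$-algebras $A=D_0\to D_1\to\cdots$, an elementary chain $V=V_0\subset V_1\subset\cdots$, and compatible maps $D_n/g\to V_n$, such that
\[L_{D_n}\otimes^L V_n\text{ is a flat module in degree }0.\tag{$*$}\]
Given $D_n$, choose a polynomial $D_n$-algebra $P$ with a surjection $P\to V_n$. Let $I$ be its kernel, and put $D_{n+1}=P[I/g]$ and $S=D_{n+1}/g$.

By $(*)$ and Proposition~\ref{gr}, $L_{V_n/P}[-1]$ is a submodule of a flat $V_n$-module, hence is flat. It equals $I/I^2$, and Quillen's theorem on quasiregular ideals \cite{Qui} gives $\mathrm{gr}_IP=\Sym(I/I^2)$. Therefore
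\[S=\Sym(I/I^2)/(\bar g-1),\]
where $\bar g$ is the class of $g$ in $I/I^2$.

Let $\n\subset P$ be the preimage of $\m_{V_n}$, with residue field $\kappa$. By $(*)$, the map $H_1(L_\kappa)\to\n/\n^2$ is injective, so $p\notin\n^2$. Hence $g\notin\n^2$, and $\bar g$ is nonzero in $I/I^2\otimes\kappa$. By Lazard's theorem, $I/I^2$ is a filtered colimit of finite free modules in which $\bar g$ is part of a basis. So $S$ is a filtered colimit of polynomial $V_n$-algebras. By compactness, there is a $V_n$-algebra map from $S$ to an elementary extension $V_{n+1}$.

We check $(*)$ for $M=L_{D_{n+1}}\otimes^LV_{n+1}$. The complex $L_S\otimes^LV_{n+1}$ is a module $\bar M$, which is an extension of a flat module by $\Omega_{V_n}\otimes V_{n+1}$. By Lemma~\ref{uni}, its torsion submodules are totally ordered. As $g$ is a nonzerodivisor, $M$ is a module and there is an exact sequence
\[0\to V_{n+1}\xrightarrow{dg}M\to\bar M\to0.\]
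In particular, $M_{\mathrm{tors}}$ embeds in $\bar M$. Since $g\in p+\fa^2$, we have $dg=\varpi e$ for some $e\in M$, where $\varpi$ generates $\fa V_{n+1}$. The element $e$ is not torsion. Its image therefore generates a copy of $V_{n+1}/\varpi\neq0$ in $\bar M$ which meets $M_{\mathrm{tors}}$ trivially. These two torsion submodules are comparable, so $M_{\mathrm{tors}}=0$. This proves $(*)$.

The systems $D_n/g$ and $V_n$ are interleaved, so they have the same colimit. Let $D$ be the localization of $\colim D_n$ at the preimage of the maximal ideal of $\bigcup V_n$.
\end{proof}

\begin{lemma}\label{tilt}
Let $T$ be a local ring, $\fa$ a finitely generated proper ideal, and $t\in\fa^2$ a nonzerodivisor. Suppose that the ideals of $T/t$ are totally ordered, and put $J=\bigcap t^nT$. Then $\fa$ is principal and $T/J$ is a valuation ring.
\end{lemma}

\begin{proof}
The ideal $\fa$ is principal modulo $t\in\fa^2$, so $\fa=(x)$ by Nakayama's lemma. Write $t=xy$ with $y\in\fa$.

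We claim that every $a\notin(t)$ divides $t$. If $x\in(a,t)$, then $x(1-cy)\in(a)$ for some $c$, so $a\mid x$. Otherwise $a\in(x,t)=(x)$. Then $a=xa'$ with $a'\notin(y)=(y,t)$, so $y\in(a',t)$ and, as before, $a'\mid y$. This proves the claim.

It follows that the elements outside $(t)$ are totally ordered by divisibility. Every element outside $J$ has the form $t^na$ with $a\notin(t)$. Such elements are totally ordered by divisibility and divide powers of $t$, so their products lie outside $J$.
\end{proof}

In Proposition~\ref{lift}, the sequence $(g,p)$ is regular, so $g$ is a nonzerodivisor on $D/p$. Thus Lemma~\ref{tilt} applies to $T=D/p$ and $t=g$.

\subsection{Proof of the factorization theorem}

\begin{proof}[Proof of Theorem~\ref{fact}]
Let $\phi\colon C\to W$ be given. Enlarge $C$ and choose $N$ as in Proposition~\ref{np}(2).

Suppose first that $p=xy$ with $x,y\in\m_V$. Apply Proposition~\ref{lift} to $A=\Lambda[x,y]$, $\fa=(x,y)$ and $g=p-xy$. Put $V_\infty=D/g$, and let $\hat D$ be the $g$-adic completion of $D$. The rings $D/g^m$ are $p$-torsion-free. Hence $\hat D$ is flat over $\Lambda$ and $\hat D/p=\lim D/(g^m,p)$. By Lemma~\ref{tilt}, $\hat D/p$ is a valuation ring. By Theorem~\ref{res} and Proposition~\ref{np}(1), $\hat D/p^N$ is ind-smooth over $\Lambda/p^N$.

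Smooth $\Lambda/p^N$-algebras lift to $\Lambda$ \cite[07M8]{Stacks}. So there are a smooth $\Lambda$-algebra $B$, elements $x,y\in B$, and a factorization of $\phi$ modulo $p^N$,
\[C\xrightarrow{\sigma}B/(p-xy,\,p^N)\xrightarrow{\psi}V_\infty/p^N,\]
with $\psi(x)=x$ and $\psi(y)=y$. Given $\sigma$, the existence of such a $\psi$ amounts to a finite system of polynomial equations with coefficients in $V$. We may therefore take $\psi$ with values in $V/p^N=W/p^N$.

Since $W$ is henselian, $\psi$ lifts to a map $B\to W$. It sends $p-xy$ into $p^NW$, so it extends to
\[B_1=B[z]/(p-xy-p^Nz)\to W.\]
Let $\n\subset B[z]$ be the preimage of $\m_W$. The defining equation is congruent to $p$ modulo $\n^2$, so $B_1$ is regular at $\n$. After inverting an element, $B_1$ is a regular domain, flat over $\Lambda$. By Proposition~\ref{np}(2), $\phi$ factors through a smooth $B_1$-algebra, which is regular.

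If $p$ is not such a product, then $V/p$ is a field. So $W/p^N$ is ind-smooth by Proposition~\ref{np}(1), and the same argument applies with $B_1=B$.
\end{proof}

\begin{corollary}\label{indreg}
Every henselian mixed valuation ring $V$ is a filtered colimit of regular $\Lambda$-algebras of finite type. In particular, Proposition~\ref{coh} applies.
\end{corollary}

\begin{proof}
Let $C\to V$ be a map with $C$ of finite type. Then $C[1/p]\to V[1/p]$ factors through a smooth $\Q$-algebra $C'$. Multiplying generators of $C'$ by a power of $p$, we find a finitely generated $C$-subalgebra which maps to $V$ and has generic fiber $C'$. Apply Theorem~\ref{fact} to it.
\end{proof}

Fix a chart. Call an $A$-algebra of finite type \emph{$Y$-smooth} if it is smooth over $\Lambda$ at all points over $Y$. At these points $g$ is a regular parameter, since $g\equiv p$ modulo the square of the maximal ideal.

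\begin{lemma}\label{dil}
\begin{enumerate}
\item Let $P$ be $Y$-smooth, and let $I\ni g$ be an ideal with $P/I$ regular along $Y$. Then $P[I/g]$ is $Y$-smooth, and $\Spec P[I/g]/g\to\Spec P/I$ is an affine bundle over a neighborhood of $Y$.
\item If $V$ is henselian in Proposition~\ref{lift}, the ring $D$ constructed there is a filtered colimit of $Y$-smooth algebras.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near $Y$, this is a chart of the blowup of a regular scheme in a regular center. It is regular, with regular exceptional divisor $V(g)$. At points over $Y$ it follows that $p$ is a regular parameter, which gives smoothness. The class $\bar g\in I/I^2$ vanishes nowhere on $Y$, so the exceptional divisor is the affine bundle $\bar g=1$ in the normal bundle.

(2) Suppose that the assertion holds for $D_n$, hence for $P$. By Corollary~\ref{indreg}, $P\to V_n$ is a filtered colimit of surjections from $Y$-smooth algebras onto regular algebras killed by $g$. Indeed, any map from a $Y$-smooth stage of $P$ to a regular stage of $V_n$ becomes surjective after adjoining variables, and the images of these variables in $V_n$ lift to $P$. Now apply (1).
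\end{proof}

\subsection{Purity for a lift}

\begin{proposition}\label{purelift}
Let $D$ be as in Lemma~\ref{dil}(2), and write $V=D/g$. Then
\[\pur_g\colon\Gamma_Y(V,\EE)\to\Gamma_Y(D,\EE(1)[2])\]
is an equivalence for $\EE=\MZ(j)$ and all $j$.
\end{proposition}

\begin{proof}
Let $\C(\EE)$ be the cofiber. This functor preserves colimits. By (P2) and continuity, it vanishes on $\KGL$ and on the twists of $\MZ_\Q$. It suffices to show that $\C(\mathsf F^j/\ell)=0$ for all $j$ and all primes $\ell$.

We first describe both sides. The ring $V$ is a henselian valuation ring, and $Y$ is cut out in it by a divisor $\varpi$ of $p$. The source is thus the fiber of $\EE(V)\to\EE(V[1/\varpi])$.

Let $\EE$ lie in the localizing subcategory generated by the twists of $\MZ$ and $\KGL$, which contains $\mathsf F^j$. By (P2) and (P3), $\pur_p$ identifies the target with $\Gamma_Y(T,\EE)$, where $T=D/p$. In the notation of Lemma~\ref{tilt}, $Y$ is cut out in $T$ by $x$, and $x$ acts invertibly on $J$. Let $V^\flat$ be the henselization of $T/J$. We have $V^\flat/g=V/p$, since $V/p$ is henselian. By Milnor and Nisnevich excision, the target is the fiber of
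\[\EE(V^\flat)\to\EE(V^\flat[1/x]).\]
All four rings $V$, $V[1/\varpi]$, $V^\flat$, $V^\flat[1/x]$ are henselian valuation rings.

Motivic cohomology vanishes in negative weights, so we may assume $j\geq0$. By Proposition~\ref{coh}(4), both sides are $(j-1)$-connective for $\EE=\mathsf F^j/\ell$. Hence
\begin{equation}\label{lower}
\pi_m\C(\mathsf F^j/\ell)=0\qquad\text{for }m\leq j-2.
\end{equation}

Next we show that $\C(\MZ/\ell(j))$ lies in cohomological degrees $\geq j$. For $\ell=p$, apply Proposition~\ref{coh}(2) to $V$ and to $V[1/\varpi]$. It shows that the source lies in degrees $\geq j+1$. The target lies in degrees $\geq j$ by Proposition~\ref{coh}(3), and the assertion follows. For $\ell\neq p$, both sides map to their \'etale counterparts, with cofibers in degrees $\geq j+1$ by Proposition~\ref{coh}(1). These maps are compatible with $\pur_g$ and $\pur_p$, which are \'etale equivalences by Gabber's theorem. The assertion follows again.

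Thus $\C(\MZ/\ell(i)[2i])$ has no homotopy above degree $i$. Since the slice filtration is exhaustive, $\C((\KGL/\mathsf F^j)/\ell)$ has no homotopy above degree $j-1$. As $\C(\KGL)=0$, we get $\pi_m\C(\mathsf F^j/\ell)=0$ for $m\geq j-1$. Together with \eqref{lower}, this completes the proof.
\end{proof}

\subsection{End of the proof}

The lift $D$ is not functorial, so we compare it with a construction that is. For an $A/g$-algebra $R$, let $A[R]$ be the polynomial algebra on the set $R$, and put
\[\tilde R=A[R][I/g],\qquad I=\ker(A[R]\to R).\]
For $\EE=\MZ(j)$ we have a natural map
\[\theta_R\colon\Gamma_Y(R,\EE)\to\Gamma_Y(\tilde R/g,\EE)\xrightarrow{\pur_g}\Gamma_Y(\tilde R,\EE(1)[2]).\]
Both sides commute with filtered colimits in $R$.

\begin{lemma}\label{indep}
Let $B$ be $Y$-smooth and $g$-torsion-free. Let $P\to B$ be a surjection from a polynomial $A$-algebra in finitely many variables, and let $I=\ker(P\to B/g)$. Then $B'=P[I/g]\to B$ induces an equivalence on $\Gamma_Y(-,\MZ(j))$.
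\end{lemma}

\begin{proof}
By Lemma~\ref{dil}, $B'$ is $Y$-smooth. Let $Y_B$ and $Y_{B'}$ be the preimages of $Y$. There is an affine bundle $q\colon Y_{B'}\to Y_B$, with a section $s$ given by $B'\to B$. Let $K$ and $K'$ be the $!$-restrictions of $\MZ(j)$ to $Y_B$ and $Y_{B'}$. As the ambient schemes are smooth, these are shifted twists of $\omega$. So $K'$ lies in the image of $q^*$. By homotopy invariance, it suffices to show that the base change map $s^*K'\to K$ is an equivalence. This is Nisnevich-local on $Y_B$.

The identity of $B$ and the map $B\to B/g\to B'/g$ define a map
\[B\to B\times_{B/g}B'/g,\]
whose target is a quotient of $B'$. By smoothness, it lifts to the henselization of $B'$ at any point of $s(Y_B)$. We get a local retraction $r$ of $\Spec B'$ onto $\Spec B$. It is smooth, being a retraction of an immersion of smooth schemes. The function $r^*g$ is a multiple of $g$ and restricts to $g$ on $\Spec B$, so it is a unit multiple. Hence $r^{-1}(Y_B)=Y_{B'}$, and $r^*K\simeq K'$ by smooth base change. The composite $K=s^*r^*K\simeq s^*K'\to K$ is the identity.
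\end{proof}

\begin{lemma}\label{stalk}
The map $\theta_V$ is an equivalence for every henselian valuation ring $V$ over $A/g$.
\end{lemma}

\begin{proof}
If the closed point of $V$ does not map to $Y$, both sides vanish. Assume that it does.

Suppose that $V$ has characteristic $p$. It is then ind-smooth. By Lemma~\ref{dil}(1), the first map in $\theta_V$ is an equivalence, and $\tilde V$ is a filtered colimit of $Y$-smooth algebras in which $g$ divides $p$. Both are regular parameters along $Y$, so they generate the same ideal near $Y$. We conclude by (P3).

Suppose that $V$ is mixed. An elementary extension of $V$ is a filtered colimit of $V$-algebras that retract onto $V$. The homotopy groups of $\cofib\theta_V$ therefore inject into those for such an extension. So we may assume that $V=D/g$, with $D$ as in Lemma~\ref{dil}(2).

Let $D'=A[D][I'/g]$, where $I'=\ker(A[D]\to V)$. A set-theoretic section of $D\to V$ gives maps
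\[\tilde V\to D'\to D.\]
The first is a polynomial extension. The second is a filtered colimit of maps as in Lemma~\ref{indep}. Both therefore induce equivalences on $\Gamma_Y$. They identify $\theta_V$ with the map of Proposition~\ref{purelift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pure}]
Let $Z$ be a regular arithmetic scheme. Near a closed point of characteristic $p$, embed it in an affine space, with equations forming part of a regular system of parameters. After omitting one of them, the others are independent together with $p$. Thus, locally, $Z$ is a divisor $\iota\colon V(g)\to\Spec A$ with $A$ smooth over $\Z$.

We must show that $\iota^*\MZ\to\iota^!\MZ(1)[2]$ is an equivalence. Smooth $Z$-schemes lift locally to smooth $A$-schemes. By the coniveau filtration, it is then enough to prove the following, for all such $(A,g)$, all $z\in Z$ and all $j$. After shrinking $A$ around $z$, the map
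\begin{equation}\label{goal}
\pur_g\colon\Gamma_Y(A/g,\MZ(j))\to\Gamma_Y(A,\MZ(j+1)[2]),\qquad Y=\overline{\{z\}},
\end{equation}
is an equivalence.

If $Z$ is smooth over $\Z$ at $z$, this is (P1). Otherwise $z$ has some characteristic $p>0$, and $p\in\m_{Z,z}^2$. Let $\fa\subset A$ be generated by lifts of regular parameters of $\mathcal O_{Z,z}$. After localizing $A$ and multiplying $g$ by a unit, $(A,\fa,g)$ is a chart and $Y=V(p,\fa)$ is smooth over $\F_p$.

The purity map of the regular immersion $Y\to\Spec A$ is an equivalence, by (P3) and homotopy purity over $\F_p$. It factors through \eqref{goal}, so \eqref{goal} is surjective on homotopy groups.

The source of $\theta$ is a cdh sheaf. By Lemma~\ref{stalk}, it maps by an equivalence to the cdh sheafification of the target. Hence $\theta_{A/g}$ has a retraction. By naturality for $A\to\widetilde{A/g}$, the map $\theta_{A/g}$ is \eqref{goal} followed by a pullback. So \eqref{goal} is also injective on homotopy groups.
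\end{proof}

\section{Applications}\label{app}

\subsection{Modules over algebraic cobordism}

In view of \S\ref{proofmain}, the next result completes the proof of Theorem~\ref{main}.

\begin{proposition}
The spectrum $\MGL$ is pure.
\end{proposition}

\begin{proof}
Let $Z=V(g)\subset\Spec A$ be as above, and let $\C(\EE)$ be the cofiber of $\pur_g$ for $Y=Z$. It suffices to show that $\C(\MGL(j))=0$.

The integral Hopkins--Morel equivalence \cite[Theorem 7.2]{BH} identifies $\MZ$ with the quotient of $\MGL$ by the generators of the Lazard ring. By \cite{Spi10}, it follows that $\MGL/f_n\MGL$ is a finite extension of shifted twists of $\MZ$, and that the effective cover $f_n\MGL$ is a colimit of spectra $\MGL(m)[2m]$ with $m\geq n$. Theorem~\ref{pure} gives
\[\C(\MGL(j))\simeq\C((f_n\MGL)(j))\qquad\text{for all }n.\]
Over a Noetherian base of dimension $d$, motivic localization lowers connectivity by at most $d$ \cite{Dru}. The right-hand side is built from sections over $Z$, $\Spec A$ and $\Spec A[1/g]$, so its connectivity tends to infinity with $n$.
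\end{proof}

\subsection{Nearby cycles at the residue characteristic}

\begin{corollary}
Let $\RR$ be as in Theorem~\ref{main}, and let $X$ be an arithmetic scheme. Let $j\colon X[1/p]\to X$ and $i\colon X_{\F_p}\to X$ be the immersions. Then $i^*j_*$ preserves constructible objects, and on them
\[\DD\,i^*j_*\simeq i^*j_*\,\DD[-1].\]
For $X=\Spec\Z$, it sends constructible objects to dualizable objects of $\M(\F_p)$.
\end{corollary}

\begin{proof}
Theorem~\ref{main} gives constructibility and $\DD i^*j_*\simeq i^!j_!\DD$. Localization gives $i^!j_!\simeq i^*j_*[-1]$. By Theorem~\ref{res} and cdh descent, the constructible objects over $\F_p$ are generated by motives of smooth proper schemes, which are dualizable.
\end{proof}

\end{document}
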